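\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}
\newtheorem*{exa*}{Examples}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Nrd}{\operatorname{Nrd}}

\title{Zero-cycles on quadric fibrations over number fields}
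\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to C$ be a fibration in quadrics of dimension at least $3$ over a curve over a number field $k$. Colliot-Th\'el\`ene and Skorobogatov asked whether the kernel of $CH_0(X)\to CH_0(C)$ is zero, or at least finite. Suresh treated the case where $k$ is totally imaginary. We compute this kernel for every number field. It is a finite group, determined by the real points of $X$ and $C$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $0$. By a quadric fibration we mean a dominant morphism $\pi:X\to Y$ of smooth, projective, geometrically integral $k$-varieties whose generic fibre is a smooth quadric. We write $CH_0(X/Y)$ for the kernel of $\pi_*:CH_0(X)\to CH_0(Y)$, and $A_0(X)$ for the group of zero-cycle classes of degree $0$.

Over a number field the group $CH_0(X)$ is conjectured to be finitely generated. If the base is a curve $C$, then by the Mordell--Weil theorem the conjecture amounts to the finiteness of the torsion group $CH_0(X/C)$. For conic fibrations this finiteness is due to Bloch \cite{Bl} when $C=\PP^1$, and to Gros, \^Okochi and Salberger in general (see \cite{Gr}). In 1993, Colliot-Th\'el\`ene and Skorobogatov \cite{CS} proved it in relative dimension $2$. They asked whether $CH_0(X/C)$ is zero, or at least finite, in relative dimension at least $3$.

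Parimala and Suresh \cite{PS95} proved finiteness when the generic fibre is defined by a Pfister neighbour. In 2020, Suresh \cite{Su} showed that every class in $H^3(k(C),\Z/2)$ is a symbol if $k$ is totally imaginary, and he deduced that $CH_0(X)$ is finitely generated for such $k$. As far as we know, the question has remained open for fields with a real place, in particular for $k=\Q$. We answer it for all number fields.

\begin{thm*}
Let $k$ be a number field and $\pi:X\to C$ a quadric fibration of relative dimension at least $3$ over a curve. For a real place $v$, let $s_v$ be the number of connected components of $C(k_v)\setminus\pi(X(k_v))$. Then
$$
CH_0(X/C)\simeq\bigoplus_{v\ \mathrm{real}}(\Z/2)^{\max(s_v-1,0)},
$$
and the map $CH_0(X/C)\to\prod_v CH_0(X_{k_v}/C_{k_v})$ is bijective. In particular, $CH_0(X)$ is finitely generated.
\end{thm*}

Thus the group is always finite, but its order is unbounded, already for $k=\Q$ and $C=\PP^1$. We also show that $A_0(X)$ is finite for a quadric fibration of relative dimension at least $3$ over $\PP^n$ (Theorem \ref{thm:Pn}).

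Following \cite{CS}, we reduce to determining the norm group of a quadratic form $q$ over $k(C)$. As in \cite{CS,PS95,Su}, this group is studied through cohomology of degree three and Kato's Hasse principle. The new step is to split the relevant class by the square root of a \emph{value of $q$}. Such a value exists over each field $k_v(C)$, only finitely many places impose a condition, and the conditions are open. A global value is then found by weak approximation. The results of \cite{Su} are not used.

\section{Preliminaries}

Quadratic forms over fields are assumed nondegenerate, and $H^i(-)$ denotes \'etale cohomology with coefficients in $\Z/2$.

Let $q$ be a form of dimension at least $2$ over a field $F$ of characteristic $0$. Its norm group $N_q(F)\subset F^*$ is generated by the norms from the finite extensions of $F$ over which $q$ is isotropic. By Knebusch's norm principle, $N_q(F)$ is the set of products of an even number of nonzero values of $q$ (see \cite[\S 2]{CS}). It contains $F^{*2}$ and the norm groups of the subforms of $q$, and it is unchanged when $q$ is scaled. If $q\perp -fq$ is isotropic, then $f\in N_q(F)$.

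\begin{lem}\label{lem:five}
Suppose that $\dim q=5$ and $\det q=1$. For $f\in F^*$ put
$$\theta=(f)\cup[C_0(q)]\in H^3(F),$$
where $C_0(q)$ is the even Clifford algebra. Let $s$ be a vector with $q(s)\ne0$, and let $q_s$ be the restriction of $q$ to $s^\perp$. Then $f\in N_{q_s}(F)$ if and only if $\theta$ vanishes over $L=F(\sqrt{q(s)})$.
\end{lem}

\begin{proof}
The form $q_s$ has dimension $4$ and determinant $q(s)$. Over $L$ it is similar to the norm form of a quaternion algebra $A$, and $N_{q_s}(F)=F^*\cap\Nrd(A^*)$ by \cite[\S 2]{CS}. We have $C_0(q)\simeq C(-q(s)q_s)$, and this algebra becomes $M_2(A)$ over $L$. So $\theta_L=(f)\cup[A]$. By \cite[Theorem 12.2]{MS}, this class is zero exactly when $f\in\Nrd(A^*)$.
\end{proof}

Besides the Hasse--Minkowski theorem, we need the following arithmetic results.

\begin{thm}\label{thm:known}
Let $C$ be a smooth, projective, geometrically integral curve over a number field $k$.
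\begin{enumerate}
\item {\rm(Kato \cite[Theorem 0.8]{Ka})} The map $H^3(k(C))\to\prod_v H^3(k_v(C))$ is injective, where $v$ runs over all places of $k$.
\item {\rm(Leep \cite{Le}; see also \cite{PS10,PS14})} If $v$ is finite, every form of dimension at least $9$ over $k_v(C)$ is isotropic.
\item {\rm(Witt \cite{Wi})} If $v$ is real, a form of dimension at least $3$ over $k_v(C)$ is isotropic as soon as it is indefinite at all but finitely many points of $C(k_v)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:hensel}
Let $R$ be a noetherian henselian local ring in which $2$ is invertible. Let $\cC$ be a smooth proper curve over $R$, and $\cD\subset\cC$ a closed subscheme which is finite \'etale over $R$. Then restriction to the closed fibre is an isomorphism $H^i(\cC\setminus\cD)\simeq H^i(\cC_0\setminus\cD_0)$.
\end{lem}

\begin{proof}
Purity for the smooth pair $(\cC,\cD)$ gives a Gysin sequence
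$$
H^{i-2}(\cD)\to H^i(\cC)\to H^i(\cC\setminus\cD)\to H^{i-1}(\cD)\to H^{i+1}(\cC),
$$
compatible with that of the closed fibre. Apply proper base change to $\cC$ and $\cD$, and then the five lemma.
\end{proof}

We now fix an integral model of a quadratic form. Let $k$ be any field of characteristic $0$, let $C$ be a smooth, projective, geometrically integral $k$-curve, and put $F=k(C)$. Let $q=\langle a_1,\dots,a_r\rangle$ be a form over $F$ with $r\ge5$. For each closed point $P$, choose $e_P\in\{0,1\}$ such that at least three of the integers $\ord_P(a_i)$ are congruent to $e_P$ modulo $2$. Then $E=\sum e_PP$ is a reduced divisor. Let $\cE_i\subset F$ be the invertible sheaf defined by the conditions $\ord_P(a_ix^2)\ge e_P$, and let $\cE=\bigoplus\cE_i$. We obtain a quadratic form $q:\cE\to\cO_C(-E)$. In local bases at $P$ it reads
\begin{equation}\label{eq:model}
q_1(x)+t\,q_2(y),\qquad \dim q_1\ge3,
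\end{equation}
where $t$ is a uniformizer and $q_1,q_2$ are diagonal forms with unit coefficients. We call $P$ \emph{degenerate} if $\dim q_2>0$. There are finitely many such points. Let $\cX\to C$ be the zero scheme of $q$ in the bundle of lines of $\cE$.

The next description is due to Colliot-Th\'el\`ene and Skorobogatov \cite{CS}. We include a proof of the version that we use.

\begin{prop}\label{prop:CS}
Let $\pi:X\to C$ be a quadric fibration with generic fibre $q=0$. Then $\pi_*$ induces an injection
$$CH_0(X)\longrightarrow \Div(C)/\dv N_q(F).$$
It identifies $CH_0(X/C)$ with $D/k^*N_q(F)$, where
$$
D=\{f\in F^*:\ \ord_P(f)\text{ is even whenever }\cX_P(k(P))=\emptyset\}.
$$
\end{prop}

\begin{proof}
Consider any proper $C$-scheme with generic fibre $q=0$. Divisors of functions on vertical curves have direct image $0$. The direct images of divisors of functions on horizontal curves generate $\dv N_q(F)$. So the map is defined for every such scheme, compatibly with direct images.

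Take first the scheme $\cX$. The degree $CH_0(\cX_P)\to\Z$ over $k(P)$ is injective for every $P$. For a smooth fibre this is Swan's theorem \cite{Sw}, and a singular fibre is a cone with a rational vertex. The image is $\Z$ if $\cX_P$ has a $k(P)$-point, and $2\Z$ otherwise, by Springer's theorem. This proves both assertions for $\cX$.

In the notation of (\ref{eq:model}), the singular locus of $\cX$ is given by $t=x=q_2(y)=0$. Along it, $x$, $t$ and $w=q_2(y)$ are part of a system of local coordinates, and $\cX$ has equation $q_1(x)+tw=0$. Blowing up this locus therefore gives a smooth variety. Every fibre of the blow-up is a point or a smooth isotropic quadric of positive dimension. Hence the blow-up induces an isomorphism on $CH_0$, by \cite[Proposition 1.8]{CP}. The birational invariance of $CH_0$ for smooth projective varieties gives the result for $X$.
\end{proof}

\section{Main results}

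From now on $k$ is a number field. We keep the notation $C$, $F$, $q$, $E$, $\cE$, and we write $F_v=k_v(C)$. Call $f\in F^*$ \emph{$q$-positive} if, for every real place $v$, it is positive at all but finitely many of the points of $C(k_v)$ where $q$ is definite. Equivalently, $q\perp-fq$ is indefinite at all but finitely many real points. Every element of $N_q(F)$ is $q$-positive. We will prove the converse, beginning with dimension $5$.

\begin{lem}\label{lem:local}
Assume that $\dim q=5$ and that $f$ is $q$-positive. For each finite or real place $v$, there is a subbundle $\cT_v\subset\cE_{k_v}$ of rank $3$ such that:
\begin{enumerate}
\item $q$ does not vanish identically on any fibre of $\cT_v$;
\item $f\in N_{q_s}(F_v)$ for every rational section $s$ of $\cT_v$ with $q(s)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the $F_v$-variety of pairs of vectors $(u,w)$ which span a nondegenerate plane and satisfy $q(u)=fq(w)\ne0$. It is a dense open subset of the affine quadric defined by $q\perp-fq$. This form has dimension $10$, and it is isotropic over $F_v$ by Theorem \ref{thm:known}. So $V$ is smooth and $F_v$-rational. In particular it satisfies weak approximation at any finite set of closed points of $C_{k_v}$.

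For $(u,w)\in V(F_v)$, let $\cT_v$ be the subbundle with generic fibre $\langle u,w\rangle^\perp$. Condition (2) holds, since $u,w\in s^\perp$ and $f=q(u)/q(w)$. Condition (1) holds at a nondegenerate point, where a totally isotropic subspace has dimension at most $2$.

Let $P$ be a degenerate closed point of $C_{k_v}$. Let $K$ be the completion of $F_v$ at $P$, and $O$ its valuation ring. The reduction of $\langle u,w\rangle^\perp$ at $P$ is a locally constant function of $(u,w)\in V(K)$. By weak approximation, it suffices to find one point of $V(K)$ for which (1) holds at $P$. We use (\ref{eq:model}), and denote reduction by a bar.

If $\bar q_1$ is anisotropic, every isotropic vector in the fibre at $P$ lies in the radical, which has dimension at most $2$. Then any point of $V(K)$ will do.

If $\bar q_1$ is isotropic, then $q_1$ splits off a hyperbolic plane $H$ over $O$. Since $\dim q_1\ge3$, there is an integral vector orthogonal to $H$ on which $q_1$ takes a unit value. It is enough to choose a basis $u,w$ of $H\otimes K$ with $q(u)=fq(w)\neq 0$.
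\end{proof}

\begin{prop}\label{prop:five}
If $\dim q=5$, every $q$-positive element $f\in F^*$ lies in $N_q(F)$.
\end{prop}

\begin{proof}
After scaling we may assume that $\det q=1$. Put $\theta=(f)\cup[C_0(q)]$. Choose a nonempty finite set $\Sigma$ of closed points of $C$, containing the support of $E$, such that $\theta$ comes from a class in $H^3(C\setminus\Sigma)$. We denote that class by $\theta$ as well.

\smallskip
a. \emph{The class $\theta$ vanishes over $F_v$ for almost all $v$.}
The pair $(C,\Sigma)$ and the class $\theta$ spread out over a dense open subscheme of the spectrum of the ring of integers of $k$. For almost all finite $v$, Lemma \ref{lem:hensel} applies to this model over the ring of integers of $k_v$. The closed fibre of the complement of $\Sigma$ is an affine curve over a finite field, so its $H^3$ is zero. Hence $\theta_{F_v}=0$.

Let $S$ be the finite set of places with $\theta_{F_v}\ne0$. It contains no complex place.

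\smallskip
b. \emph{A family of double covers.}
For $v\in S$, take $\cT_v$ as in Lemma \ref{lem:local}. Choose a divisor $M$ on $C$ such that $\deg(2M-E)>0$ and each $\cT_v(M)$ is globally generated. Regard $H^0(C,\cE(M))$ as an affine space over $k$. Let $B$ be the open subset of those $s$ for which the section $q(s)$ of $\cO_C(2M-E)$ has only simple zeros, none of them in $\Sigma$.

For $s\in B$, the divisor of $q(s)$ as a section of $\cO_C(2M)$ is reduced and nonempty. The equation $y^2=q(s)$ therefore defines a double cover $\cC\to C\times B$ which is smooth and proper over $B$, with geometrically connected fibres. Over the points of $E$ the cover is ramified for all $s$, and over the other points of $\Sigma$ it is \'etale for all $s$. Thus the reduced inverse image $\cD$ of $\Sigma\times B$ is finite \'etale over $B$. We pull $\theta$ back to $\cC\setminus\cD$.

For $v\in S$ put
$$
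B_v=\{s\in B(k_v):\ \theta=0\text{ in }H^3(k_v(\cC_s))\}.
$$

\smallskip
c. \emph{The set $B_v$ is nonempty.}
Consider the divisor $q=0$ in the total space of $\cT_v(M)$. It contains no fibre, by Lemma \ref{lem:local}(1). By construction, its generic fibre is the cone of a nondegenerate ternary form. So this divisor is reduced. The evaluation map from $H^0(\cT_v(M))\times C_{k_v}$ to the total space is smooth and surjective, so the inverse image of the divisor is reduced too. Since the characteristic is $0$, it follows that $q(s)$ has simple zeros for a general section $s$ of $\cT_v(M)$. These zeros avoid $\Sigma$, again by (1).

Hence some section $s$ of $\cT_v(M)$ lies in $B(k_v)$. By Lemma \ref{lem:local}(2) and Lemma \ref{lem:five}, it lies in $B_v$.

\smallskip
d. \emph{The set $B_v$ is open in $B(k_v)$.}
Let $s\in B_v$, and let $R$ be the henselization of the local ring of $B_{k_v}$ at $s$. The class $\theta$ vanishes on the complement of finitely many closed points in $\cC_s\setminus\cD_s$. As $\cC_R$ is smooth and $R$ is henselian, these points lift to closed subschemes of $\cC_R$ which are finite \'etale over $R$. They are disjoint from each other and from $\cD_R$, because this holds on the closed fibre. Let $\cD'$ be their union with $\cD_R$. By Lemma \ref{lem:hensel}, $\theta$ vanishes on $\cC_R\setminus\cD'$.

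The divisor $\cD'$ and this vanishing descend to an \'etale neighbourhood $(B',s')\to(B_{k_v},s)$ with $s'\in B'(k_v)$. The image of $B'(k_v)$ is contained in $B_v$. It is a neighbourhood of $s$, by the implicit function theorem.

\smallskip
By c, d and weak approximation in affine space, there is $s\in B(k)$ which lies in $B_v$ for all $v\in S$. (If $S$ is empty, then $\theta_F=0$ by Theorem \ref{thm:known}(1), and Lemma \ref{lem:five} already gives the result.) The class $\theta$ vanishes in $H^3(k_v(\cC_s))$ for every place $v$, since for $v\notin S$ it vanishes over $F_v$. Theorem \ref{thm:known}(1), applied to the curve $\cC_s$, shows that $\theta$ vanishes over $k(\cC_s)=F(\sqrt{q(s)})$. By Lemma \ref{lem:five}, $f\in N_{q_s}(F)\subset N_q(F)$.
\end{proof}

A subform of $q$ can be definite at points where $q$ is not. To pass to higher dimension, we must therefore choose the subform according to $f$. We first adjust $f$ at finitely many points.

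\begin{lem}\label{lem:completion}
Assume that $\dim q\ge5$ and that $f$ is $q$-positive. For every finite set $\Sigma$ of closed points of $C$, there is $g\in N_q(F)$ such that $f/g$ takes the value $1$ at each point of $\Sigma$.
\end{lem}

\begin{proof}
Let $K=\kappa((t))$ be the completion of $F$ at a point $P\in\Sigma$, where $\kappa=k(P)$. We claim that $f\in N_q(K)$. Up to scaling, $q_K\simeq q_1\perp tq_2$ with $q_1,q_2$ defined over $\kappa$ and $\dim q_1\ge3$. Modulo squares, $f=ct$ or $f=c$ with $c\in\kappa^*$. At each real place of $\kappa$, the form $q\perp-fq$ is indefinite for both signs of $t$.

Suppose that $f=ct$. Then $q\perp-fq\simeq\phi\perp-ct\,\phi$, where $\phi=q_1\perp-cq_2$. So $\phi$ is indefinite at every real place of $\kappa$. It has dimension at least $5$, hence it is isotropic by the Hasse--Minkowski theorem. Thus $f\in N_q(K)$.

Suppose that $f=c$. Let $T$ be the set of real places of $\kappa$ at which $c<0$ and $q_1$ is definite. At these places $q_2$ must be indefinite. If $T$ is empty, put $b=1$. Otherwise weak approximation gives vectors $u,u'$ over $\kappa$ such that $b=q_2(u)q_2(u')$ is negative at the places of $T$ and positive at the other real places. In both cases $b\in N_q(K)$, and $bc>0$ wherever $q_1$ is definite. The form $q_1\perp-bc\,q_1$ has dimension at least $6$ and is indefinite at every real place, so it is isotropic. Hence $bc\in N_q(K)$, and the claim follows.

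Now write $f=\prod_{j=1}^{2m}q(u_{j,P})$ in the completion at each $P\in\Sigma$. We may take $m$ independent of $P$, since $1=q(u)\,q(u/q(u))$. Approximate the $u_{j,P}$ simultaneously by vectors $u_j$ over $F$, and put $g=\prod_jq(u_j)$.
\end{proof}

We will use the following consequence of the Weierstrass approximation theorem and the density of $k$ in $\prod_{v\ \mathrm{real}}k_v$. If $U$ is an affine $k$-variety and the sets $K_v\subset U(k_v)$ are compact, then
\begin{equation}\label{eq:dense}
\cO(U)\text{ has dense image in }\prod_{v\ \mathrm{real}}C^0(K_v,\R).
\end{equation}

\begin{prop}\label{prop:norm}
If $\dim q\ge5$, then $N_q(F)$ is the group of $q$-positive elements of $F^*$.
\end{prop}

\begin{proof}
Let $f$ be $q$-positive. Choose a nonempty finite set $\Sigma$ of closed points such that the coefficients $a_i$ of $q$ are units on the affine curve $U=C\setminus\Sigma$. By Lemma \ref{lem:completion}, we may assume that $f=1$ on $\Sigma$. For a real place $v$, let $K_v$ be the closure in $C(k_v)$ of the set where $f<0$. It is a compact subset of $U(k_v)$. If all the $K_v$ are empty, apply Proposition \ref{prop:five} to any subform of dimension $5$.

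Assume that some $K_v$ is nonempty. The signs of the $a_i$ are constant on each connected component of $U(k_v)$. On a component which meets $K_v$, both signs occur, because $f$ is $q$-positive. So there are locally constant maps $u,w:K_v\to\R^r$ with $q(u)>0>q(w)$. By (\ref{eq:dense}), there are $u,w\in\cO(U)^r$ which satisfy these inequalities on all the $K_v$. They span a nondegenerate plane over $F$. Let $q'$ be a subform of dimension $5$ containing this plane. Then $f$ is $q'$-positive, and Proposition \ref{prop:five} gives $f\in N_{q'}(F)\subset N_q(F)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\pi:X\to C$ be a quadric fibration of relative dimension at least $3$ over a curve over a number field $k$. For a real place $v$, let $s_v$ be the number of connected components of $\Omega_v=C(k_v)\setminus\pi(X(k_v))$. Then
$$
CH_0(X/C)\simeq\bigoplus_{v\ \mathrm{real}}(\Z/2)^{\max(s_v-1,0)},
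$$
and the map $CH_0(X/C)\to\prod_vCH_0(X_{k_v}/C_{k_v})$ is bijective.
\end{thm}

\begin{proof}
Let $q$ define the generic fibre. We first describe $\Omega_v$ in terms of the model $\cX$. Let $\Omega_v'\subset C(k_v)$ be the open set where the form on the fibre of $\cE$ is definite. Its boundary consists of degenerate points. By (\ref{eq:model}), near a degenerate point $q$ is definite for at most one sign of $t$. Hence $\Omega_v'$ has finitely many components, their closures are pairwise disjoint, and the complement of $\Omega'_v$ has no isolated point. Since $X$ is smooth and proper, $\pi(X(k_v))$ is the closure of its intersection with any dense Zariski open subset of $C$. As $X$ and $\cX$ agree over such a subset, we get $\Omega_v=\Omega_v'$.

A degenerate fibre of $\cX$ has a rational point. By the Hasse--Minkowski theorem, it follows that $\cX_P(k(P))=\emptyset$ if and only if some point of some $\Omega_v$ lies above $P$. So the group $D$ of Proposition \ref{prop:CS} consists of the functions which have even order at every point of every $\Omega_v$. Such a function has a well-defined sign on each component. This gives a homomorphism
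$$
\mathrm{sgn}:D\longrightarrow\prod_{v\ \mathrm{real}}\{\pm1\}^{\pi_0(\Omega_v)}.
$$
Its kernel is $N_q(F)$, by Proposition \ref{prop:norm}.

The map $\mathrm{sgn}$ is surjective. Indeed, let $U$ be the complement in $C$ of a closed point with totally imaginary residue field. By (\ref{eq:dense}), there is $f\in\cO(U)$ with no zero on the compact sets $\overline\Omega_v$ and with prescribed signs on their components. Such an $f$ lies in $D$.

The image of $k^*$ under $\mathrm{sgn}$ consists of all families which are constant on each $\Omega_v$. Proposition \ref{prop:CS} now gives the formula.

Finally, apply Proposition \ref{prop:CS} over $k_v$. If $v$ is finite or complex, then $N_q(F_v)=F_v^*$, by Theorem \ref{thm:known}(2) or Tsen's theorem. So $CH_0(X_{k_v}/C_{k_v})=0$. If $v$ is real, the argument above applies with Theorem \ref{thm:known}(3) in place of Proposition \ref{prop:norm}. It identifies $CH_0(X_{k_v}/C_{k_v})$ with the quotient of $\{\pm1\}^{\pi_0(\Omega_v)}$ by the constants. These identifications commute with extension of scalars, which proves the last assertion.
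\end{proof}

The Mordell--Weil theorem and the known cases of relative dimension $1$ and $2$ (\cite{Gr}, \cite{CS}) now give:

\begin{cor}
For every quadric fibration $X\to C$ of positive relative dimension over a curve over a number field, $CH_0(X)$ is finitely generated.
\end{cor}

We turn to fibrations over projective space. Let $X$ be a smooth projective $k$-variety and $v$ a real place. Counting the real points of a zero-cycle in each connected component defines a homomorphism
$$\mathrm{cl}_v:CH_0(X)\longrightarrow H_0(X(k_v),\Z/2),$$
see \cite{CI}. The next lemma is a version over number fields of the description of its kernel given there over $\R$.

\begin{lem}\label{lem:imaginary}
Let $X$ be smooth, projective and geometrically integral of dimension $d\ge3$, and let $X^\circ\subset X$ be a dense open subset. Let $z$ be a zero-cycle with $\mathrm{cl}_v(z)=0$ for every real place $v$. Then $z$ is rationally equivalent to a cycle supported on points of $X^\circ$ with totally imaginary residue fields.
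\end{lem}

\begin{proof}
By the moving lemma, we may assume that the support $|z|$ lies in $X^\circ$ and is nonempty. Embed $X$ in a projective space, and let $h$ be the sum of the squares of the coordinates.

Let $v$ be a real place. The points of $X(k_v)$ at which $z$ has odd multiplicity can be joined in pairs by disjoint smoothly embedded arcs which avoid the rest of $|z|$. Extend the arcs slightly at both ends. Choose $d-1$ smooth functions on $X(k_v)$ which vanish on the arcs and at the real points of $|z|$, and whose differentials are independent along the arcs. Each of them is a combination, with smooth coefficients, of functions $G/h^m$, where $G$ is a homogeneous polynomial of degree $2m$ vanishing on $|z|$. Applying the Weierstrass theorem to the coefficients, we see that it is a $C^1$-limit of such functions.

Take $m$ large, and use weak approximation and Bertini's theorem. We obtain polynomials $G_1,\dots,G_{d-1}$ over $k$ which give close approximations at all real places and cut out a smooth connected curve $Z\subset X$ containing $|z|$. By the implicit function theorem, the two points of each pair lie on the same component of $Z(k_v)$.

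Thus $z$ has even degree on every component of $Z(k_v)$, and the real line bundle defined by $\cO_Z(z)$ on $Z(k_v)$ has a continuous section without zeros. Approximate these sections in the same way. For large $m'$ we find a section $\sigma$ of $\cO_Z(z)(2m')$ over $k$ with no real zero and no zero on the finite set $Z\setminus X^\circ$. The bundle $\cO_Z(2m')$ has a section $\sigma'$ with the same properties. Then $z$ is rationally equivalent to $\dv\sigma-\dv\sigma'$.
\end{proof}

\begin{thm}\label{thm:Pn}
Let $\pi:X\to\PP^n$ be a quadric fibration of relative dimension at least $3$ over a number field $k$. Then the map
$$
A_0(X)\longrightarrow\bigoplus_{v\ \mathrm{real}}H_0(X(k_v),\Z/2)
$$
is injective. In particular $A_0(X)$ is finite.
\end{thm}

\begin{proof}
Let $U\subset\A^n$ be a dense open subset over which $\pi$ is a smooth quadric bundle. By Lemma \ref{lem:imaginary}, a class in the kernel is represented by a cycle $z=\sum n_ix_i$ on $\pi^{-1}(U)$ with all $k(x_i)$ totally imaginary. We may assume that $z\neq0$ as a cycle.

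Choose distinct monic irreducible polynomials $p_i\in k[t]$ and isomorphisms $k[t]/(p_i)\simeq k(x_i)$. By the Chinese remainder theorem, there is a morphism $\varphi:\A^1\to\A^n$ which agrees with $\pi\circ x_i$ on each of these closed points. Let $X'$ be a smooth projective compactification of $\varphi^{-1}(U)\times_{\PP^n}X$ to which the maps to $X$ and to $\PP^1$ extend. Then $X'\to\PP^1$ is a quadric fibration, defined by some form $q$ over $k(t)$.

The cycle $z$ lifts to a cycle $z'$ on $X'$ whose direct image in $\PP^1$ is the divisor of $f=\prod p_i^{n_i}$; here we use $\deg z=0$. No $p_i$ has a root at any real place, so $f$ is $q$-positive. By Propositions \ref{prop:norm} and \ref{prop:CS}, $z'=0$ in $CH_0(X')$. Hence $z=0$ in $CH_0(X)$.
\end{proof}

\begin{rem*}
The argument relies on Kato's Hasse principle and on the $u$-invariant of $p$-adic curves. It does not address the finiteness of $CH_0(X/C)$ over finitely generated fields of positive transcendence degree over $\Q$.
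\end{rem*}

\begin{exa*}
(1) Let $p\in\Q[t]$ be a separable polynomial with exactly $2s>0$ real roots. Let $X\to\PP^1_\Q$ be a quadric fibration with generic fibre
$$x_1^2+x_2^2+x_3^2+x_4^2=p(t)x_0^2.$$
The set where $p<0$ consists of $s$ arcs of $\PP^1(\R)$, so $A_0(X)\simeq(\Z/2)^{s-1}$.

(2) Let $C$ be the elliptic curve $y^2=x^3-x$ over $\Q$, let $Q$ be the quadric $x_0^2+\dots+x_4^2=0$, and let $X=C\times Q$. Then $X(\R)=\emptyset$ and $C(\R)$ has two components, so $CH_0(X/C)\simeq\Z/2$. Thus, over a base of positive genus, the maps $\mathrm{cl}_v$ need not detect $CH_0(X/C)$.

(3) Let $X\subset\PP^m\times\PP^n$ be a smooth hypersurface of bidegree $(2,d)$ over a number field, with $m\ge4$ and $d,n\ge1$. By Theorem \ref{thm:Pn}, $CH_0(X)$ is finitely generated. It is infinite cyclic if $X(k_v)$ is connected or empty for every real place $v$.
\end{exa*}

\begin{thebibliography}{PS95}

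\bibitem[Bl]{Bl} S. Bloch, On the Chow groups of certain rational surfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981), 41--59.

\bibitem[CI]{CI} J.-L. Colliot-Th\'el\`ene and F. Ischebeck, L'\'equivalence rationnelle sur les cycles de dimension z\'ero des vari\'et\'es alg\'ebriques r\'eelles, \emph{C. R. Acad. Sci. Paris} 292 (1981), 723--725.

\bibitem[CP]{CP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable, \emph{Ann. Sci. \'Ecole Norm. Sup.} 49 (2016), 371--397.

\bibitem[CS]{CS} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, Groupe de Chow des z\'ero-cycles sur les fibr\'es en quadriques, \emph{K-Theory} 7 (1993), 477--500.

\bibitem[Gr]{Gr} M. Gros, 0-cycles de degr\'e 0 sur les surfaces fibr\'ees en coniques, \emph{J. reine angew. Math.} 373 (1987), 166--184.

\bibitem[Ka]{Ka} K. Kato, A Hasse principle for two dimensional global fields, with an appendix by J.-L. Colliot-Th\'el\`ene, \emph{J. reine angew. Math.} 366 (1986), 142--183.

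\bibitem[Le]{Le} D. B. Leep, The $u$-invariant of $p$-adic function fields, \emph{J. reine angew. Math.} 679 (2013), 65--73.

\bibitem[MS]{MS} A. S. Merkurjev and A. A. Suslin, $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982), 1011--1046.

\bibitem[PS95]{PS95} R. Parimala and V. Suresh, Zero-cycles on quadric fibrations: finiteness theorems and the cycle map, \emph{Invent. Math.} 122 (1995), 83--117.

\bibitem[PS10]{PS10} R. Parimala and V. Suresh, The $u$-invariant of the function fields of $p$-adic curves, \emph{Ann. of Math.} 172 (2010), 1391--1405.

\bibitem[PS14]{PS14} R. Parimala and V. Suresh, Period-index and $u$-invariant questions for function fields over complete discretely valued fields, \emph{Invent. Math.} 197 (2014), 215--235.

\bibitem[Su]{Su} V. Suresh, Third Galois cohomology group of function fields of curves over number fields, \emph{Algebra Number Theory} 14 (2020), 701--729.

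\bibitem[Sw]{Sw} R. G. Swan, Zero cycles on quadric hypersurfaces, \emph{Proc. Amer. Math. Soc.} 107 (1989), 43--46.

\bibitem[Wi]{Wi} E. Witt, Theorie der quadratischen Formen in beliebigen K\"orpern, \emph{J. reine angew. Math.} 176 (1937), 31--44.

\end{thebibliography}

\end{document}
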